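\documentclass{amsart}
\usepackage{amssymb}

\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HC}{\mathcal{HC}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\bJ}{\mathbf{J}}
\newcommand{\bV}{\mathbf{V}}
\newcommand{\bY}{\mathbf{Y}}
\newcommand{\Perv}{\mathrm{Perv}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\nb}{\overline{\mathfrak{n}}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ann}{Ann}
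\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\re}{Re}

\title{Gluing Harish-Chandra modules from their Jacquet modules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that a Harish-Chandra module is the same thing as a compatible system of Jacquet modules attached to the sets of at most two simple restricted roots.
Sets of at most one root already determine homomorphisms and submodules.
\end{abstract}

\maketitle

\section{Introduction}
The Jacquet module of a Harish-Chandra module, introduced by Casselman~\cite{Cas}, is its ``value at infinity''.
It controls the asymptotic expansions of matrix coefficients~\cite{HS2}, and Emerton-Nadler-Vilonen~\cite{ENV} obtained it from nearby cycles on the flag variety.
Abe-Mieda~\cite{AM} carried this picture to the symmetric variety $G/K$.
They attached a partial Jacquet functor to each orbit of the De Concini-Procesi compactification~\cite{DP} and identified it with the limit toward that orbit.

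For eigenfunctions on a Riemannian symmetric space, the passage to the boundary can be reversed: an eigenfunction is recovered from its boundary value, and all possible boundary values are known~\cite{KKMOOT}.
The same two questions arise for representations.
Can one recover a Harish-Chandra module from its limits, and which systems of limits occur?
The classical result in this direction is Casselman's subrepresentation theorem, which says that a non-zero module has a non-zero limit.
In this paper we answer both questions.

Let $G_\R = K_\R A_\R N_\R$ be a reductive group in the Harish-Chandra class, not necessarily linear, and $\Pi$ the set of simple restricted roots.
For $\Theta\subset\Pi$, let $L_{\Theta,\R}N_{\Theta,\R}$ be the standard parabolic subgroup whose Levi factor has $\Theta$ as its simple roots.
Fraktur letters stand for complexified Lie algebras, $\nb_\Theta$ is opposite to $\fn_\Theta$, and $K_\Theta$ is the complexification of $K_\R\cap L_{\Theta,\R}$.
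Following \cite{AM}, write $\HC_\Theta$ for the category of finitely generated $Z(\fg)$-finite $(\fg,K_\Theta)$-modules on which $\fn_\Theta$ acts locally nilpotently.
Thus $\HC = \HC_\Pi$ is the category of Harish-Chandra modules, and $\HC_\emptyset$ is a version of the category $\mathcal{O}$.
For $\Theta\subset\Theta_1$, the Jacquet functor $J_\Theta\colon\HC_{\Theta_1}\to\HC_\Theta$ sends $V$ to the sum of the generalized weight spaces, for the split center of $\fl_\Theta$, in
\[
	\widehat{J}_\Theta(V) = \varprojlim_k V/\nb_\Theta^kV.
\]
There are canonical isomorphisms $J_{\Theta'}\circ J_\Theta\simeq J_{\Theta'}$ for $\Theta'\subset\Theta$.

For $r\ge 0$, a \emph{boundary datum of rank $r$} is a family $\bV = (V_\Theta)_{\#\Theta\le r}$ of objects $V_\Theta\in\HC_\Theta$, together with isomorphisms $\varphi_{\Theta',\Theta}\colon J_{\Theta'}(V_\Theta)\to V_{\Theta'}$ for $\Theta'\subsetneq\Theta$ such that
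\[
	\varphi_{\Theta'',\Theta'}\circ J_{\Theta''}(\varphi_{\Theta',\Theta}) = \varphi_{\Theta'',\Theta}.
\]
Let $\cB_r$ be the category of such data.
We have a functor $\bJ_r\colon\HC\to\cB_r$ given by $\bJ_r(V) = (J_\Theta(V))_{\#\Theta\le r}$.
Casselman's theorem says that $\bJ_0$ is faithful.
Our main theorem is the following.

\begin{thm}[Theorem~\ref{thm:gluing}, Proposition~\ref{prop:sharp}]\label{thm:main}
\leavevmode
\begin{enumerate}
\item The functor $\bJ_1$ is fully faithful, and its essential image is closed under subquotients.
\item For every $r\ge 2$, the functor $\bJ_r\colon\HC\to\cB_r$ is an equivalence of categories.
\item If $\#\Pi\ge 1$ then $\bJ_0$ is not full, and if $\#\Pi\ge 2$ then $\bJ_1$ is not essentially surjective.
\end{enumerate}
\end{thm}

In other words, to give a Harish-Chandra module is to give an object $X\in\HC_\emptyset$ and, for each simple root $\alpha$, a realization of $X$ as the Jacquet module of an object of $\HC_{\{\alpha\}}$.
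The only requirement is that any two of these realizations come from a common object of $\HC_{\{\alpha,\beta\}}$.
No condition on the infinitesimal character is needed.
Part (1) has content when $\#\Pi\ge2$ and part (2) when $\#\Pi\ge3$.
In these cases an action of $K$ is not among the data, and it has to be created.
It is found in the following place.
For $\bV\in\cB_1$, each completion $\widehat{V}_\alpha = \widehat{J}_{\{\alpha\}}(V_{\{\alpha\}})$ is a submodule of $\widehat{V}_\emptyset = \widehat{J}_\emptyset(V_\emptyset)$.
As an analogue of the Poisson transform, put
\[
	\cP(\bV) = \Bigl\{v\in\bigcap_{\alpha\in\Pi}\widehat{V}_\alpha\Bigm| \dim U(\fk)v<\infty\Bigr\}.
\]

\begin{thm}\label{thm:inverse}
Assume that $\Pi\ne\emptyset$.
For $\bV\in\cB_1$, the space $\cP(\bV)$ is a Harish-Chandra module, and $\bJ_1(\cP(\bV))$ is the largest subobject of $\bV$ which comes from $\HC$.
We have $\cP(\bJ_1(V)) = V$ for all $V\in\HC$.
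In particular, $\cP$ inverts the equivalence in Theorem~\ref{thm:main} \textup{(2)}.
\end{thm}

Combined with \cite{AM}, Theorem~\ref{thm:main} becomes a theorem of Lefschetz type for the boundary of $G/K$: a Borel-equivariant perverse sheaf on $G/K$ is the same as a compatible system of limits along the orbits with $\#\Theta\le 2$ (Corollary~\ref{cor:perverse}).

A model for Theorem~\ref{thm:main} comes from split $p$-adic groups.
Representations generated by their Iwahori-fixed vectors are modules over an affine Hecke algebra~\cite{Bor}, and the Jacquet functors are the restrictions to parabolic subalgebras.
In Bernstein's presentation of this algebra, a generator involves at most one simple root and a relation at most two.
This gives the analogues of (1) and (2) for one block.
For the whole $p$-adic category they fail because of supercuspidal representations, whereas for real groups they hold for all modules.
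Tits' presentation of a group as an amalgam of parabolic subgroups of rank two~\cite{Tits} and the colimit theorem of Tao-Travkin~\cite{TT} are in the same spirit.

Since \cite{AM}, the Jacquet functor has been studied through its adjoints and averaging functors~\cite{Yom,CGY,GY}, through $\mathcal{D}$-modules of matrix coefficients~\cite{BZG}, and for smooth representations~\cite{CWYZ,XY}.
Gaitsgory-Yom Din~\cite{GY} also proposed to assemble the Jacquet functors of all parabolic subgroups into a complex of Deligne-Lusztig type.
As far as we know, neither the homomorphisms nor the objects of $\HC$ have been described in terms of boundary data.

The proof is a computation with one module $Q$, which is generated by a finite-dimensional representation of $K$ and has a very regular infinitesimal character.
Its Jacquet modules have compatible filtrations indexed by the little Weyl group $W$.
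We build a homomorphism from $\bJ_r(Q)$ to a boundary datum one step at a time.
At the step $w\in W$, each descent of $w$ prescribes the next extension, and the datum attached to a pair of descents forces their prescriptions to agree.
Tensoring with finite-dimensional representations then reaches all objects.
This last device goes back to Bernstein-Gelfand~\cite{BG}.
For the trivial $K$-type, the lemma on principal series which we need is close to Kostant's cyclicity theorem~\cite{Kos}, and the filtration of $J_\emptyset(Q)$ is due to Collingwood~\cite{Col} and Abe~\cite{Abe}.

The paper is organized as follows.
Section~\ref{sec:jacquet} collects the properties of the Jacquet functors.
In Section~\ref{sec:dominant}, we identify $K$-multiplicity spaces with weight spaces of the Jacquet module.
The module $Q$ and its filtrations are constructed in Section~\ref{sec:filtration}, and the gluing theorem is proved in Section~\ref{sec:gluing}.
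Section~\ref{sec:complements} contains the remaining statements.

\section{The Jacquet functors}\label{sec:jacquet}
The results of this section are known; see \cite{HS2} and, for linear groups, \cite[Sections 3, 4]{AM}.
We include short proofs in the generality which we need.

Let $M = K_\emptyset$ be the complexified centralizer of $A_\R$ in $K_\R$, $\Sigma^+$ the set of positive restricted roots, and $W$ the little Weyl group.
For $\Theta\subset\Pi$, put
\[
	\fp_\Theta = \fl_\Theta\oplus\fn_\Theta,\qquad
	\fa_\Theta = \bigcap_{\alpha\in\Theta}\Ker\alpha,\qquad
	\fn^\Theta = \fn\cap\fl_\Theta,\qquad
	\nb^\Theta = \nb\cap\fl_\Theta,
\]
and let $W_\Theta\subset W$ be the subgroup generated by the reflections $s_\alpha$ $(\alpha\in\Theta)$.
Let $\rho_\Theta\in\fa^*$ be half the trace of $\fa$ on $\fn_\Theta$, and $\rho = \rho_\emptyset$.
The group $L_{\Theta,\R}$ is again in the Harish-Chandra class, and $K_\Theta = MK_\Theta^\circ$.
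Define $\gamma_\Theta\colon Z(\fg)\to Z(\fl_\Theta)$ by $z-\gamma_\Theta(z)\in\nb_\Theta U(\fg)\fn_\Theta$.
For a $\fg$-module $V$, the algebra $Z(\fg)$ acts on $V/\nb_\Theta V$ and on $V^{\fn_\Theta}$ through $\gamma_\Theta$.
We write $\Gamma_\nu(V)$ for a generalized weight space, and $V_\chi$ for the component with generalized infinitesimal character $\chi$.
In subscripts, $\{\alpha\}$ is abbreviated to $\alpha$.

We use the following classical facts.
\begin{itemize}
\item[(H1)] A Harish-Chandra module is finitely generated over $U(\nb)$~\cite{CO}.
If a $\fg$-module $V$ is $Z(\fg)$-finite, then $V/\nb_\Theta^kV$ and $\{v\in V\mid\fn_\Theta^kv = 0\}$ are $Z(\fl_\Theta)$-finite~\cite[Section 2]{HS1}.
\item[(H2)] If $V$ is a non-zero Harish-Chandra module, then $V/\nb V\ne0$~\cite{Cas}.
\item[(H3)] (Artin-Rees property, \cite[Section 4.2]{MR}.) If $V'\subset V$ are finitely generated $U(\nb)$-modules, then for each $k$ there is $k'$ with $V'\cap\nb_\Theta^{k'}V\subset\nb_\Theta^kV'$.
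\end{itemize}
A subset of $\fa_\Theta^*$ is called \emph{bounded above} if it is contained in finitely many sets of the form $\nu-\Z_{\ge0}\Pi|_{\fa_\Theta}$.

\begin{lem}\label{lem:weights}
Each $V\in\HC_\Theta$ is finitely generated over $U(\nb)$.
We have $V = \bigoplus_{\nu\in\fa_\Theta^*}\Gamma_\nu(V)$, and the weights are bounded above.
The spaces $\Gamma_\nu(V)$ and $V^{\fn_\Theta}$ are Harish-Chandra modules of $L_{\Theta,\R}$.
\end{lem}
\begin{proof}
Take a finite-dimensional generating subspace which is stable under $K_\Theta$ and $\fn_\Theta$.
The $\fl_\Theta$-module $E$ which it generates is $\fn_\Theta$-stable and is killed by a power of $\fn_\Theta$.
By (H1), $E$ is a Harish-Chandra module of $L_{\Theta,\R}$, and $V^{\fn_\Theta}$ has finitely many weights.
The lemma follows since $V$ is a quotient of $U(\nb_\Theta)\otimes E$.
\end{proof}

Let $\Theta\subset\Theta_1$ and $V\in\HC_{\Theta_1}$.
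The actions of $\fg$ and $K_\Theta$ extend to $\widehat{J}_\Theta(V)$ by continuity, and $J_\Theta(V) = \bigoplus_{\nu\in\fa_\Theta^*}\Gamma_\nu(\widehat{J}_\Theta(V))$.
We put $J = J_\emptyset$, and we denote the functors $J$ and $\widehat{J}_\emptyset$ of the group $L_{\Theta,\R}$ by $J^\Theta$ and $\widehat{J}^\Theta$.

\begin{prop}\label{prop:jacquet}
Let $\Theta'\subset\Theta\subset\Theta_1$ and $V\in\HC_{\Theta_1}$.
\begin{enumerate}
\item We have $J_\Theta(V)\in\HC_\Theta$, $\widehat{J}_\Theta(V) = \prod_\nu\Gamma_\nu(J_\Theta(V))$, $J_{\Theta_1}(V) = V$, and
\[
	J_\Theta(V)/\nb_\Theta^kJ_\Theta(V) = V/\nb_\Theta^kV.
\]
Hence $J_{\Theta'}(J_\Theta(V)) = J_{\Theta'}(V)$.
\item The functor $J_\Theta\colon\HC_{\Theta_1}\to\HC_\Theta$ is exact and faithful.
\item For a finite-dimensional $(\fg,K)$-module $F$, we have $J_\Theta(V\otimes F) = J_\Theta(V)\otimes F$, compatibly with \textup{(1)}.
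\item For $Y\in\HC_\Theta$, we have $\widehat{J}_\emptyset(Y) = \prod_{\nu\in\fa_\Theta^*}\widehat{J}^\Theta(\Gamma_\nu(Y))$ and $J(Y)^{\fn_\Theta} = J^\Theta(Y^{\fn_\Theta})$.
\end{enumerate}
\end{prop}
\begin{proof}
(1)
By Lemma~\ref{lem:weights} and (H1), $V/\nb_\Theta^kV$ is a Harish-Chandra module of $L_{\Theta,\R}$.
The module $\nb_\Theta^kV/\nb_\Theta^{k+1}V$ is a quotient of $\nb_\Theta^{\otimes k}\otimes(V/\nb_\Theta V)$.
Therefore the weights are bounded above uniformly in $k$, and $\Gamma_\nu(V/\nb_\Theta^kV)$ is independent of $k$ for large $k$.
This gives the formulas weight by weight.
It also shows that $\fn_\Theta$ acts locally nilpotently on $J_\Theta(V)$, and that finitely many weight spaces generate $J_\Theta(V)$ over $U(\nb_\Theta)$.
Hence $J_\Theta(V)\in\HC_\Theta$.
The last assertion follows from $\nb_\Theta\subset\nb_{\Theta'}$.

(2)
The exactness follows from (H3).
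If $J(V) = 0$, then $V/\nb V = 0$.
By (H2) for $L_{\Theta_1,\R}$, we get $V/\nb_{\Theta_1}V = 0$, so $V = 0$ by Lemma~\ref{lem:weights}.
Thus $J = J\circ J_\Theta$ is faithful, and so is $J_\Theta$.

(3)
Since $\nb_\Theta$ acts nilpotently on $F$, the filtrations $\nb_\Theta^k(V\otimes F)$ and $(\nb_\Theta^kV)\otimes F$ are cofinal.

(4)
An element of $\nb^k$ is a sum of products $u_1u_2$ of weight vectors $u_1\in U(\nb^\Theta)$ and $u_2\in U(\nb_\Theta)$, where the weight of $u_1u_2$ is a sum of $k$ negative roots.
Fix $\nu$.
If $\Gamma_\nu(u_1u_2Y)\ne0$, then $u_2$ lies in a finite-dimensional space which does not depend on $k$.
Hence the filtrations $\Gamma_\nu(\nb^kY)$ and $(\nb^\Theta)^k\Gamma_\nu(Y)$ are cofinal, and we get the first formula.
For the second, apply (2) and (3) for $L_{\Theta,\R}$ to the weight spaces of the exact sequence $0\to Y^{\fn_\Theta}\to Y\to Y\otimes\fn_\Theta^*$.
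\end{proof}

For $\bV\in\cB_r$, we usually identify $J_{\Theta'}(V_\Theta)$ with $V_{\Theta'}$.
Since $J$ is faithful, a morphism $\bV\to\bV'$ is the same as a family of homomorphisms $f_\Theta\colon V_\Theta\to V'_\Theta$ such that $J(f_\Theta) = f_\emptyset$.
By Proposition~\ref{prop:jacquet}, the category $\cB_r$ is abelian, and the functors $\bJ_r$ and $\bV\mapsto V_\emptyset$ are exact and faithful.
In particular, each object of $\cB_r$ is noetherian.
An element of $Z(\fg)$ which kills $V_\emptyset$ kills every $V_\Theta$, and we have $\bV = \bigoplus_\chi\bV_\chi$.
Tensoring with $F$ is an exact functor on $\cB_r$, adjoint to tensoring with $F^*$.
These functors and this adjunction are compatible with $\bJ_r$.

\section{$K$-types and dominant weights}\label{sec:dominant}
Let $\ft$ be a Cartan subalgebra of $\fm$ defined over $\R$, and $\fh = \ft\oplus\fa$.
We denote the Weyl groups of $\fg$, $\fl_\Theta$, $\fm$ by $W_\fg$, $W_{\fl_\Theta}$, $W_\fm$.
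Fix a $W_\fg$-invariant form on $\fh^*$ which is positive definite on $\sqrt{-1}\ft_\R^*\oplus\fa_\R^*$ and makes the two summands orthogonal.
For $w\in W$, choose $\dot{w}\in W_\fg$ which preserves $\fa$ and induces $w$ on it.
It normalizes $W_\fm$ and is unique modulo $W_\fm$.
Infinitesimal characters are parameterized by $\fh^*$ as usual.
The composite of $\gamma_\Theta$ with the character of $Z(\fl_\Theta)$ with parameter $\xi-\rho_\Theta$ has parameter $\xi$.

Fix a quadruple $(\tau,\Lambda,\lambda_0,\mu)$, where $\tau$ is a finite-dimensional representation of $K$, $\Lambda\in\ft^*$, $\lambda_0\in\fa^*$, and $\mu\in\fa_\R^*$ satisfies $\langle\mu,\alpha\rangle>0$ for all $\alpha\in\Pi$.
For $t\in\Z_{>0}$, put
\[
	\lambda = \lambda_0+t\mu,
\]
and let $\chi$ be the infinitesimal character with parameter $\Lambda+\lambda$.
\emph{The statements of this section hold for all $t$ larger than a constant which depends only on the quadruple.}

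\begin{lem}\label{lem:weyl}
Let $u\in W_\fg$, and write $u(\Lambda+\lambda) = \Lambda'+\nu$ with $\Lambda'\in\ft^*$ and $\nu\in\fa^*$.
\begin{enumerate}
\item If $u\notin W_\fm$, then $\re\langle\nu,\mu\rangle<\re\langle\lambda,\mu\rangle$.
\item If $\Lambda'$ is the infinitesimal character of an irreducible constituent of $\tau|_M$, then $u\in W_\fm\dot{w}$ for some $w\in W$. In particular, $\nu = w\lambda$.
\end{enumerate}
\end{lem}
\begin{proof}
(1)
The stabilizer of $\mu$ in $W_\fg$ is $W_\fm$.
Hence $\langle u\mu-\mu,\mu\rangle<0$, while $\langle\nu-\lambda,\mu\rangle-t\langle u\mu-\mu,\mu\rangle$ does not depend on $t$.

(2)
There are finitely many possibilities for $\Lambda'$.
Since $t$ is large, we have $u\mu\in\fa_\R^*$.
Take $w\in W$ such that $w^{-1}u\mu$ is dominant.
Then $\mu$ and $\dot{w}^{-1}u\mu$ are both dominant for a positive system of $(\fg,\fh)$ compatible with $\Sigma^+$.
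Hence they are equal, and $\dot{w}^{-1}u\in W_\fm$.
\end{proof}

\begin{lem}\label{lem:top}
Let $X\in\HC_\emptyset$ satisfy $X = X_\chi$.
\begin{enumerate}
\item The space $\Gamma_{\lambda-\rho}(X)$ is killed by $\fn$ and is mapped isomorphically onto $\Gamma_{\lambda-\rho}(X/\nb X)$.
As an $\fl_\emptyset$-module, it has generalized infinitesimal character $\Lambda+\lambda-\rho$.
\item If $Z(\fg)$ acts on $X$ by $\chi$, then $\fa$ acts on $\Gamma_{\lambda-\rho}(X)$ by scalars.
\end{enumerate}
\end{lem}
\begin{proof}
The characters of $Z(\fl_\emptyset)$ in $X/\nb X$ have parameters in $W_\fg(\Lambda+\lambda)-\rho$, and $X$ is generated over $U(\nb)$ by a graded complement of $\nb X$.
By Lemma~\ref{lem:weyl} (1), no weight of $X$ belongs to $\lambda-\rho+\Sigma^+$, and (1) follows.
By the same lemma, the stabilizer of $\Lambda+\lambda$ in $W_\fg$ is contained in $W_\fm$.
Hence $\fh^*/W_\fm\to\fh^*/W_\fg$ is unramified at $\Lambda+\lambda$, which gives (2).
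\end{proof}

For an irreducible representation $\sigma$ of $M$ and $\nu\in\fa^*$, let $\pi_{\sigma,\nu}$ and $\overline{\pi}_{\sigma,\nu}$ be the Harish-Chandra modules obtained from $\sigma\otimes e^\nu$ by normalized induction from $M_\R A_\R N_\R$ and from $M_\R A_\R\overline{N}_\R$, respectively.
We need the following facts; see \cite{HS1}, \cite[Chapter IV]{BW} and \cite[Chapter 5]{Wal}.
\begin{itemize}
\item[(P1)] Evaluation at $1$ gives $\Hom_K(\tau,\overline{\pi}_{\sigma,\nu}) = \Hom_M(\tau,\sigma)$ and, for $V\in\HC$,
\[
	\Hom(V,\overline{\pi}_{\sigma,\nu}) = \Hom_{M,\fa}(V/\nb V,\sigma\otimes\C_{\nu-\rho}).
\]
\item[(P2)] For $w\in W$, the modules $\overline{\pi}_{\sigma,\nu}$ and $\overline{\pi}_{w\sigma,w\nu}$ have the same composition factors.
\item[(P3)] (Langlands, Mili\v{c}i\'c.) Assume that $\re\langle\nu,\alpha\rangle>0$ for all $\alpha\in\Pi$.
The integral $(\mathcal{A}f)(g) = \int_{\overline{N}_\R}f(\overline{n}g)\,d\overline{n}$ converges absolutely and defines $\mathcal{A}\colon\pi_{\sigma,\nu}\to\overline{\pi}_{\sigma,\nu}$.
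Its image $V_{\sigma,\nu}$ is the unique irreducible submodule of $\overline{\pi}_{\sigma,\nu}$, and the isomorphism class of $V_{\sigma,\nu}$ determines $(\sigma,\nu)$.
\end{itemize}

The next proposition is our substitute for the isomorphism between Iwahori-fixed vectors and the Jacquet module.

\begin{prop}\label{prop:stable}
For $V\in\HC$ with $V = V_\chi$, the projection from $V$ induces a bijection
\[
	\Hom_K(\tau,V)\to\Hom_M(\tau,\Gamma_{\lambda-\rho}(V/\nb V)).
\]
\end{prop}
\begin{proof}
First we show that, for all $\sigma$,
\begin{equation}\label{eq:cyclic}
	\Hom_K(\tau,V_{\sigma,\lambda}) = \Hom_K(\tau,\overline{\pi}_{\sigma,\lambda}).
\end{equation}
Write $g\in N_\R a(g)\kappa(g)$ with $a(g)\in A_\R$ and $\kappa(g)\in K_\R$.
On $\Hom_M(\tau,\sigma)$, the operator $\mathcal{A}$ is the composition with
\[
	c(\lambda) = \int_{\overline{N}_\R}a(\overline{n})^{\lambda+\rho}\,\tau(\kappa(\overline{n}))\,d\overline{n}.
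\]
As is well known, the function $a(\overline{n})^\mu$ on $\overline{N}_\R$ attains its maximum only at $\overline{n} = 1$ and tends to $0$ at infinity.
Hence the probability measure proportional to $a(\overline{n})^{\re\lambda+\rho}d\overline{n}$ converges weakly to the Dirac measure at $1$ as $t\to\infty$.
The remaining factor $a(\overline{n})^{\lambda_0-\re\lambda_0}\tau(\kappa(\overline{n}))$ is bounded, continuous and independent of $t$.
So a positive multiple of $c(\lambda)$ converges to the identity, and $c(\lambda)$ is invertible for large $t$.
We get \eqref{eq:cyclic}.

By Lemma~\ref{lem:top}, $\Gamma_{\lambda-\rho}(V/\nb V) = \Gamma_{\lambda-\rho}(J(V))$.
Thus both sides in the proposition are exact in $V$, and we may assume that $V$ is irreducible.
Then $\Gamma_{\lambda-\rho}(V/\nb V)$ is semisimple by Lemma~\ref{lem:top} (2).
By (P1) and (P3), it is $\sigma\otimes\C_{\lambda-\rho}$ if $V\simeq V_{\sigma,\lambda}$, and it is zero if $V$ is not of this form.
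In the first case, the proposition follows from \eqref{eq:cyclic} and (P1).

It remains to see that $\Hom_K(\tau,V)\ne0$ implies $V\simeq V_{\sigma,\lambda}$ for some $\sigma$.
By (H2), $V$ embeds in some $\overline{\pi}_{\sigma',\nu}$, and $\sigma'$ occurs in $\tau|_M$.
By Lemma~\ref{lem:weyl} (2), $\nu\in W\lambda$.
By (P2), $V$ is a composition factor of some $\overline{\pi}_{\sigma,\lambda}$.
By \eqref{eq:cyclic}, it is $V_{\sigma,\lambda}$.
\end{proof}

\section{Filtrations of Jacquet modules}\label{sec:filtration}
We keep the quadruple $(\tau,\Lambda,\lambda_0,\mu)$.
The set $W^\Theta = \{w\in W\mid w^{-1}\Theta\subset\Sigma^+\}$ is a system of representatives of $W_\Theta\backslash W$.
For $w\in W^\Theta$, Section~\ref{sec:dominant} applies to the group $L_{\Theta,\R}$ and the quadruple
\[
	(\tau|_{K_\Theta},\ \dot{w}\Lambda,\ w\lambda_0-\rho_\Theta,\ w\mu).
\]
Take $t$ so large that its results hold for all these pairs $(\Theta,w)$.
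For such a pair, the role of $\lambda-\rho$ is played by $w\lambda-\rho$, and we abbreviate $\Gamma_{w\lambda-\rho}$ to $\Gamma_w$.
The role of $\chi$ is played by the character $\chi_{\Theta,w}$ of $Z(\fl_\Theta)$ with parameter $\dot{w}(\Lambda+\lambda)-\rho_\Theta$.
This character is defined for all $w\in W$ and depends only on $W_\Theta w$.
The characters $\chi_{\Theta,w}$ $(w\in W^\Theta)$ are distinct.
Indeed, if $\chi_{\Theta,w} = \chi_{\Theta,w'}$, then $w\mu$ and $w'\mu$ are $W_{\fl_\Theta}$-conjugate by Lemma~\ref{lem:weyl} (1), and both are dominant for $\fl_\Theta$.

Choose $H\in\fa_\R$ such that $\alpha(H)>0$ for $\alpha\in\Pi$ and the numbers $(w\mu)(H)$ are distinct.
We call $\re\nu(H)$ the \emph{height} of $\nu\in\fa^*$.
Enumerate $W = \{w_1,\dots,w_d\}$ so that $(w_i\mu)(H)$ decreases.
Then $w_1 = 1$, and each $w\in W^\Theta$ is the first element of $W_\Theta w$.
Let $h_i$ be the height of $w_i\lambda-\rho$.
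Enlarging $t$, we assume that $h_1>\dots>h_d$.
This is the last condition on $t$.

\begin{lem}\label{lem:free}
Put $U_\tau = U(\fg)\otimes_{U(\fk)}\tau$.
There is a subalgebra $Z_0\subset Z(\fg)$, independent of $\tau$, with the following property.
For each ideal $I\subset Z_0$ of finite codimension, $U_\tau/IU_\tau$ is a Harish-Chandra module and is free over $U(\nb)$.
\end{lem}
\begin{proof}
The algebra $S(\fa) = S(\fg/(\fk+\nb))$ is finite over the image of $S(\fg)^\fg$.
By Noether normalization, there are $z_1,\dots,z_l\in Z(\fg)$, $l = \dim\fa$, whose symbols give a homogeneous system of parameters of $S(\fa)$.
Put $Z_0 = \C[z_1,\dots,z_l]$.
These symbols and a basis of $\nb$ form a homogeneous system of parameters of the polynomial ring $S(\fg/\fk)$.
Hence $\operatorname{gr}U_\tau = S(\fg/\fk)\otimes\tau$ is free over the subring which they generate.
Therefore $U_\tau$ is free over $U(\nb)\otimes Z_0$, and $U_\tau/IU_\tau$ is free over $U(\nb)$.

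Each $K$-isotypic component of $\operatorname{gr}U_\tau$ is finitely generated over $S(\fg/\fk)^K$, and this ring embeds in $S(\fa)$.
Hence each $K$-isotypic component of $U_\tau$ is finitely generated over $Z_0$, and $U_\tau/IU_\tau$ is admissible.
\end{proof}

Fix such an ideal $I$; note that the choice of $t$ does not depend on it.
Put
\[
	Q = (U_\tau/IU_\tau)_\chi,\qquad
	\cC_\Theta = \{Y\in\HC_\Theta\mid Y = Y_\chi,\ IY = 0\}.
\]
Then $Q$ is projective over $U(\nb)$, and $\Hom(Q,V) = \Hom_K(\tau,V)$ for $V\in\cC_\Pi$.
The full subcategories $\cC_\Theta$ are closed under subquotients and finite direct sums, and are preserved by the Jacquet functors.
For $w\in W^\Theta$, put
\[
	E_{\Theta,w} = (Q/\nb_\Theta Q)_{\chi_{\Theta,w}},\qquad
	E_w = E_{\emptyset,w},\qquad
	D_{\Theta,w} = U(\fg)\otimes_{U(\fp_\Theta)}E_{\Theta,w},
\]
where $\fn_\Theta$ acts trivially on $E_{\Theta,w}$.
We have $D_{\Theta,w}\in\cC_\Theta$.

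\begin{lem}\label{lem:levi}
\begin{enumerate}
\item We have $Q/\nb_\Theta Q = \bigoplus_{w\in W^\Theta}E_{\Theta,w}$.
Moreover, $E_w = \Gamma_w(Q/\nb Q)$ and $E_{\Theta,w}/\nb^\Theta E_{\Theta,w} = \bigoplus_{y\in W_\Theta w}E_y$.
\item Let $w\in W^\Theta$, and let $E$ be a Harish-Chandra module of $L_{\Theta,\R}$ such that $E = E_{\chi_{\Theta,w}}$ and $\gamma_\Theta(I)E = 0$.
Then reduction modulo $\nb^\Theta$ gives a bijection
\[
	\Hom(E_{\Theta,w},E)\to\Hom_{M,\fa}(E_w,\Gamma_w(E/\nb^\Theta E)).
\]
\end{enumerate}
\end{lem}
\begin{proof}
By the Iwasawa decomposition, $U_\tau/\nb_\Theta U_\tau = U(\fl_\Theta)\otimes_{U(\fk_\Theta)}\tau$.

(1)
A non-zero $Z(\fl_\Theta)$-primary component of $Q/\nb_\Theta Q$ is generated by the image of $\tau$.
Embed an irreducible quotient of it in a principal series of $L_{\Theta,\R}$.
We see that its infinitesimal character has a parameter $\Lambda'+\nu-\rho_\Theta$, where $\Lambda'$ belongs to a constituent of $\tau|_M$ and $\nu\in\fa^*$.
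Since it lies over $\chi$, it is one of the $\chi_{\Theta,w}$ by Lemma~\ref{lem:weyl} (2).
This proves the first formula.
The others follow from the case $\Theta = \emptyset$, because the $y\lambda$ are distinct and $\chi_{\emptyset,y}$ lies over $\chi_{\Theta,y}$.

(2)
The module $E_{\Theta,w}$ is the $\chi_{\Theta,w}$-component of the quotient of $U(\fl_\Theta)\otimes_{U(\fk_\Theta)}\tau$ by $\gamma_\Theta(I)$.
Hence the left hand side is $\Hom_{K_\Theta}(\tau,E)$.
For the same reason and by Lemma~\ref{lem:top} (1), the right hand side is $\Hom_M(\tau,\Gamma_w(E/\nb^\Theta E))$.
Now apply Proposition~\ref{prop:stable} to $L_{\Theta,\R}$.
\end{proof}

We will use the following remark several times.
Let $X\in\HC_\emptyset$, and assume that all weights of $X/\nb X$ have height at most $h_i$.
Then the same is true for $X$.
Hence $\Gamma_{w_i}(X)$ is killed by $\fn$ and is isomorphic to $\Gamma_{w_i}(X/\nb X)$.
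For example, Lemma~\ref{lem:levi} (1) shows that $\Gamma_w(J(D_{\Theta,w}))$ is killed by $\fn$ and is identified with $E_w$.

\begin{lem}\label{lem:universal}
For $w\in W^\Theta$ and $Y\in\cC_\Theta$, the map $f\mapsto J(f)$ induces a bijection
\[
	\Hom(D_{\Theta,w},Y)\to\Hom_{M,\fa}(\Gamma_w(J(D_{\Theta,w})),J(Y)^{\fn}).
\]
\end{lem}
\begin{proof}
Put $E = (Y^{\fn_\Theta})_{\chi_{\Theta,w}}$.
The left hand side is $\Hom(E_{\Theta,w},E)$.
By Proposition~\ref{prop:jacquet} (4), we have $\Gamma_w(J(D_{\Theta,w})) = \Gamma_w(J^\Theta(E_{\Theta,w}))$ and $J(Y)^\fn = J^\Theta(Y^{\fn_\Theta})^{\fn^\Theta}$.
The $\chi_{\emptyset,w}$-component of the last space is contained in $J^\Theta(E)$.
By Lemma~\ref{lem:top} (1) for $L_{\Theta,\R}$, this component is $\Gamma_w(J^\Theta(E))\simeq\Gamma_w(E/\nb^\Theta E)$.
Therefore our map is the bijection of Lemma~\ref{lem:levi} (2).
\end{proof}

\begin{lem}\label{lem:basis}
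Let $Y\in\HC_\Theta$.
Assume that $Y/\nb_\Theta^kY$ is projective over $U(\nb_\Theta)/\nb_\Theta^kU(\nb_\Theta)$ for all $k$.
Then any family of generalized $\fa_\Theta$-weight vectors which lifts a basis of $Y/\nb_\Theta Y$ is a basis of $Y$ over $U(\nb_\Theta)$.
\end{lem}
\begin{proof}
The family generates $Y$ because the weights are bounded above.
It gives a basis of $Y/\nb_\Theta^kY$ because $U(\nb_\Theta)/\nb_\Theta^kU(\nb_\Theta)$ is a local ring with nilpotent radical.
Since $\bigcap_k\nb_\Theta^kU(\nb_\Theta) = 0$, it satisfies no relation.
\end{proof}

\begin{prop}\label{prop:filtration}
There are filtrations $0 = Q_\Theta^0\subset Q_\Theta^1\subset\dots\subset Q_\Theta^d = J_\Theta(Q)$ in $\HC_\Theta$, for all $\Theta\subset\Pi$, with the following properties.
\begin{enumerate}
\item If $\Theta'\subset\Theta$, then $Q_{\Theta'}^i\subset J_{\Theta'}(Q_\Theta^i)$.
\item If $w_i\notin W^\Theta$, then $Q_\Theta^i = Q_\Theta^{i-1}$.
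\item If $w_i\in W^\Theta$, then $Q_\Theta^i/Q_\Theta^{i-1}\simeq D_{\Theta,w_i}$. For each $Y\in\cC_\Theta$, the map
\[
	\Hom(Q_\Theta^i/Q_\Theta^{i-1},Y)\to\Hom(Q_\emptyset^i/Q_\emptyset^{i-1},J(Y))
\]
defined by $J$ and \textup{(1)} is bijective.
\item We have $\Gamma_{\lambda-\rho}(J(Q))\subset Q_\emptyset^1$.
\end{enumerate}
\end{prop}
\begin{proof}
Fix $\Theta$.
We construct $Q_\Theta^i$ inductively so that $Y^i = J_\Theta(Q)/Q_\Theta^i$ is free over $U(\nb_\Theta)$ and
\begin{equation}\label{eq:induction}
	\Ker(Q/\nb_\Theta Q\to Y^i/\nb_\Theta Y^i) = \bigoplus_{j\le i,\ w_j\in W^\Theta}E_{\Theta,w_j}.
\end{equation}
Since $Q$ is projective over $U(\nb_\Theta)$, the module $Y^0$ is free by Proposition~\ref{prop:jacquet} (1) and Lemma~\ref{lem:basis}.
By Lemma~\ref{lem:levi} (1), \eqref{eq:induction} implies that $Y^i/\nb Y^i$ is a sum of some $E_{w_j}$ with $j>i$.
Hence $Y^d = 0$, and for $i<d$,
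\begin{equation}\label{eq:height}
	\text{all weights of $J(Y^i)$ have height at most $h_{i+1}$.}
\end{equation}

Assume that $Q_\Theta^{i-1}$ is constructed, and put $w = w_i$ and $Y = Y^{i-1}$.
If $w\notin W^\Theta$, set $Q_\Theta^i = Q_\Theta^{i-1}$.
Let $w\in W^\Theta$.
By \eqref{eq:induction} and \eqref{eq:height}, $\Gamma_w(J(Y))$ is killed by $\fn$ and
\begin{equation}\label{eq:topweight}
	\Gamma_w(J(Y))\simeq\Gamma_w(Y/\nb Y) = E_w.
\end{equation}
By Lemma~\ref{lem:universal}, there is $g\colon D_{\Theta,w}\to Y$ which induces the identity of $E_w$.
Its reduction modulo $\nb_\Theta$ maps $E_{\Theta,w}$ to the component $E_{\Theta,w}$ of $Y/\nb_\Theta Y$, and this endomorphism is the identity by Lemma~\ref{lem:levi} (2).
By Lemma~\ref{lem:basis}, $g$ sends a basis of $E_{\Theta,w}$ to a part of a $U(\nb_\Theta)$-basis of $Y$.
Hence $g$ is injective and its cokernel is free.
Let $Q_\Theta^i$ be the inverse image of $g(D_{\Theta,w})$.
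This completes the construction.
We have (2) and the first half of (3), and (4) follows from \eqref{eq:height}.

We prove (1).
Put $Y' = J_{\Theta'}(Y^i) = J_{\Theta'}(Q)/J_{\Theta'}(Q_\Theta^i)$.
All weights of $J(Y')$ have height less than $h_i$.
By Lemma~\ref{lem:universal}, $\Hom(D_{\Theta',w_j},Y') = 0$ for $j\le i$ with $w_j\in W^{\Theta'}$.
Hence the natural map $Q_{\Theta'}^i\to Y'$ is zero.

Finally, let $w = w_i\in W^\Theta$.
By \eqref{eq:height} and \eqref{eq:topweight}, we have
\[
	\Gamma_w(J(Q_\Theta^i)) = \Gamma_w(J(Q)),\qquad
	\Gamma_w(J(Q_\Theta^{i-1})) = \Gamma_w(\nb J(Q)).
\]
The same formulas hold with $\emptyset$ in place of $\Theta$.
Therefore $Q_\emptyset^i/Q_\emptyset^{i-1}\to J(Q_\Theta^i/Q_\Theta^{i-1})$ is bijective on $\Gamma_w$.
Applying Lemma~\ref{lem:universal} to $\Theta$ and to $\emptyset$, we get the second half of (3).
\end{proof}

\section{Gluing}\label{sec:gluing}
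We keep the notation of Section~\ref{sec:filtration}.
Let $\iota\colon\tau\to\Gamma_{\lambda-\rho}(Q/\nb Q) = \Gamma_{\lambda-\rho}(J(Q))$ be the natural map.
The following proposition is the heart of the proof.

\begin{prop}\label{prop:extension}
Let $\bV\in\cB_r$ satisfy $V_\emptyset\in\cC_\emptyset$.
The map
\[
	\Hom(\bJ_r(Q),\bV)\to\Hom_M(\tau,\Gamma_{\lambda-\rho}(V_\emptyset)),\qquad (f_\Theta)\mapsto f_\emptyset\circ\iota,
\]
is injective if $r\ge1$, and bijective if $r\ge2$.
\end{prop}
\begin{proof}
Throughout the proof, $\#\Theta\le r$.
We have $V_\Theta\in\cC_\Theta$.
By Lemmas~\ref{lem:top} and \ref{lem:universal} and Proposition~\ref{prop:filtration} (3), (4), composition with $\iota$ identifies $\Hom(Q_\emptyset^1,V_\emptyset)$ with the right hand side.

A \emph{$\Theta$-lift} of a homomorphism $f\colon Q_\emptyset^i\to V_\emptyset$ is a homomorphism $f_\Theta\colon Q_\Theta^i\to V_\Theta$ such that $J(f_\Theta)$ restricts to $f$ on $Q_\emptyset^i\subset J(Q_\Theta^i)$.
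There is at most one $\Theta$-lift.
Indeed, if $f = 0$, then Proposition~\ref{prop:filtration} (2), (3) show by induction on $j$ that $f_\Theta$ vanishes on $Q_\Theta^j$.
If $f_\Theta$ exists and $\Theta'\subset\Theta$, then the $\Theta'$-lift exists and is given by
\begin{equation}\label{eq:lifts}
	f_{\Theta'} = J_{\Theta'}(f_\Theta)|_{Q_{\Theta'}^i}.
\end{equation}
Let $\mathcal{L}^i$ be the space of homomorphisms $Q_\emptyset^i\to V_\emptyset$ which have a $\Theta$-lift for every $\Theta$.
Then $\mathcal{L}^d = \Hom(\bJ_r(Q),\bV)$.
Since $w_1 = 1$ belongs to every $W^\Theta$, Proposition~\ref{prop:filtration} (3) gives $\mathcal{L}^1 = \Hom(Q_\emptyset^1,V_\emptyset)$.
So it is enough to prove, for $i>1$, that the restriction $\mathcal{L}^i\to\mathcal{L}^{i-1}$ is injective if $r\ge1$ and surjective if $r\ge2$.

Put $\Delta = \{\alpha\in\Pi\mid w_i^{-1}\alpha\notin\Sigma^+\}$.
This set is not empty, and $w_i\in W^\Theta$ if and only if $\Theta\cap\Delta = \emptyset$.
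Let $f\in\mathcal{L}^{i-1}$.
If $\Theta$ meets $\Delta$, then $Q_\Theta^{i-1} = Q_\Theta^i$, so we can define
\[
	f^\Theta = J(f_\Theta)|_{Q_\emptyset^i}.
\]
This is an extension of $f$ with the $\Theta$-lift $f_\Theta$.
It is the only extension of $f$ which has a $\Theta$-lift, because a $\Theta$-lift of an extension is also a $\Theta$-lift of $f$.
Taking $\Theta = \{\alpha\}$ with $\alpha\in\Delta$, we get the injectivity.

Assume that $r\ge2$.
By \eqref{eq:lifts}, $f^{\Theta'} = f^\Theta$ if $\Theta'\subset\Theta$ and $\Theta'$ meets $\Delta$.
In particular,
\[
	f^{\{\alpha\}} = f^{\{\alpha,\beta\}} = f^{\{\beta\}}\qquad(\alpha,\beta\in\Delta).
\]
Hence all $f^\Theta$ are equal to one homomorphism $f'\colon Q_\emptyset^i\to V_\emptyset$, which has a $\Theta$-lift whenever $\Theta$ meets $\Delta$.

It remains to lift $f'$ when $w_i\in W^\Theta$.
Put $D = Q_\Theta^i/Q_\Theta^{i-1}$, and form the pushout
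\[
	Y = (Q_\Theta^i\oplus V_\Theta)/\{(x,-f_\Theta(x))\mid x\in Q_\Theta^{i-1}\}\in\cC_\Theta.
\]
Let $a\colon Q_\Theta^i\to Y$ and $b\colon V_\Theta\to Y$ be the natural maps.
We have an exact sequence
\[
	0\to V_\Theta\xrightarrow{b}Y\xrightarrow{p}D\to0,
\]
in which $pa$ is the projection onto $D$.
The homomorphism $J(a)-J(b)f'\colon Q_\emptyset^i\to J(Y)$ vanishes on $Q_\emptyset^{i-1}$.
By Proposition~\ref{prop:filtration} (3), there is $s\colon D\to Y$ such that
\begin{equation}\label{eq:section}
	J(spa) = J(a)-J(b)f'\quad\text{on $Q_\emptyset^i$.}
\end{equation}
Applying $J(p)$ and using the injectivity in the same proposition, we get $ps = \mathrm{id}_D$.
Hence $a-spa = bf'_\Theta$ for some $f'_\Theta\colon Q_\Theta^i\to V_\Theta$.
By \eqref{eq:section} and the injectivity of $J(b)$, $f'_\Theta$ is a $\Theta$-lift of $f'$.
Thus $f'\in\mathcal{L}^i$.
\end{proof}

Next we let the quadruple vary, and remove the restriction on the infinitesimal character.

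\begin{lem}\label{lem:generation}
Let $r\ge1$, and let $\bV'\subsetneq\bV''\subset\bV$ be objects of $\cB_r$.
\begin{enumerate}
\item If $r\ge2$, there are $Q'\in\HC$ and $g\colon\bJ_r(Q')\to\bV$ whose image is contained in $\bV''$ but not in $\bV'$.
\item If $\bV = \bJ_r(V)$, there is such a morphism of the form $g = \bJ_r(g_0)$ with $g_0\colon Q'\to V$, also for $r = 1$.
\end{enumerate}
\end{lem}
\begin{proof}
Put $X = V''_\emptyset/V'_\emptyset\ne0$.
Take an irreducible $(M,\fa)$-submodule $\sigma\otimes\C_{\lambda_0-\rho}$ of $X^\fn$.
Let $\Lambda$ be the infinitesimal character of $\sigma$, let $\tau$ be a representation of $K$ which contains $\sigma$, and put $\mu = 4\rho$.
Choose $t$ for this quadruple as in Section~\ref{sec:filtration}, and put
\[
	F = \Bigl({\textstyle\bigwedge}^{\dim\fn}\fg\Bigr)^{\otimes2t}.
\]
The line $(\bigwedge^{\dim\fn}\fn)^{\otimes2t}\subset F$ has weight $t\mu$, is killed by $\fn$ and is fixed pointwise by $M$.
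Hence $(X\otimes F)^\fn$ contains $\sigma\otimes\C_{\lambda-\rho}$, on which $Z(\fg)$ acts by $\chi$.
Therefore the exact functor
\[
	e(\bY) = \Hom_M\bigl(\tau,\Gamma_{\lambda-\rho}((Y_\emptyset\otimes F)_\chi)\bigr)
\]
on $\cB_r$ does not vanish on $\bV''/\bV'$.
Take $x\in e(\bV'')\subset e(\bV)$ such that $x\notin e(\bV')$.

Define $Q$ using the ideal $I = Z_0\cap\Ann(V_\emptyset\otimes F)$, and put $Q' = Q\otimes F^*$.
For each quotient $\bY$ of $\bV$, Proposition~\ref{prop:extension} gives a natural injection
\[
	\Hom(\bJ_r(Q'),\bY) = \Hom(\bJ_r(Q),(\bY\otimes F)_\chi)\to e(\bY).
\]
In case (1), it is bijective, so $x$ is the image of some $g\colon\bJ_r(Q')\to\bV$.
In case (2), the composite
\[
	\Hom_K(\tau,(V\otimes F)_\chi) = \Hom(Q',V)\to\Hom(\bJ_r(Q'),\bV)\to e(\bV)
\]
is the bijection of Proposition~\ref{prop:stable}, so $x$ is the image of some $g = \bJ_r(g_0)$.
The element $x$ is zero in $e(\bV/\bV'')$ and non-zero in $e(\bV/\bV')$.
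Hence $g$ is zero modulo $\bV''$ and non-zero modulo $\bV'$.
\end{proof}

We are now ready to prove Theorem~\ref{thm:main} (1) and (2).

\begin{thm}\label{thm:gluing}
For $r\ge1$, the functor $\bJ_r$ is fully faithful and its essential image is closed under subquotients.
For $r\ge2$, it is an equivalence.
\end{thm}
\begin{proof}
Let $V\in\HC$ and $\bV''\subset\bJ_r(V)$.
Let $V'$ be the largest submodule of $V$ such that $\bJ_r(V')\subset\bV''$.
If this inclusion were strict, the image of $g_0$ in Lemma~\ref{lem:generation} (2) would contradict the choice of $V'$.
Hence each subobject of $\bJ_r(V)$ comes from a submodule of $V$.
By exactness, the essential image is closed under subquotients.

Let $f\colon\bJ_r(V_1)\to\bJ_r(V_2)$ be a morphism.
Its graph is $\bJ_r(V')$ for some $V'\subset V_1\oplus V_2$.
Since $\bJ_r$ is exact and faithful, the projection $V'\to V_1$ is an isomorphism.
So $V'$ is the graph of a homomorphism, which induces $f$.
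Thus $\bJ_r$ is full.

Let $r\ge2$ and $\bV\in\cB_r$.
The essential image is closed under finite direct sums and quotients, and $\bV$ is noetherian.
Hence $\bV$ has a largest subobject $\bV'$ in the essential image.
By Lemma~\ref{lem:generation} (1) with $\bV'' = \bV$, we have $\bV' = \bV$.
\end{proof}

\section{The inverse functor and complements}\label{sec:complements}
Let $\bV\in\cB_1$, and put $\widehat{V}_\Theta = \widehat{J}_\Theta(V_\Theta)$.
For a Harish-Chandra module $E$ of $L_{\Theta,\R}$, the map $E\to\widehat{J}^\Theta(E)$ is injective, because the faithful functor $J^\Theta$ kills the inclusion of its kernel.
By Proposition~\ref{prop:jacquet} (1), (4), we can therefore regard $\widehat{V}_\alpha$ as a submodule of $\widehat{V}_\emptyset$.

\begin{lem}\label{lem:integrate}
Assume that $\Pi\ne\emptyset$.
The $(\fg,M)$-action on $\cP(\bV)$ extends uniquely to a $(\fg,K)$-module structure.
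\end{lem}
\begin{proof}
The uniqueness follows from $K = MK^\circ$.
Since $\widehat{V}_\alpha$ is a product of algebraic $K_\alpha$-modules, each finite-dimensional $\fk$-stable subspace of it is $K_\alpha^\circ$-stable.
As $M/M^\circ$ is finite, $\cP(\bV)$ is the union of finite-dimensional subspaces $\tau$ which are stable under $\fk$ and all $K_\alpha$.
Such a $(\fk,M)$-module defines a flat connection on the bundle $K_\R\times^{M_\R}\tau$ over the connected manifold $K_\R/M_\R$, and the action extends to $K$ if its monodromy is trivial.
The monodromy is trivial on each $(K_\R\cap L_{\alpha,\R})/M_\R$.
These submanifolds contain the $1$-skeleton of the Bruhat cell decomposition of $K_\R/M_\R$ (see \cite{DKV}), so their fundamental groups generate $\pi_1(K_\R/M_\R)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:inverse}]
Let $V\in\HC$.
A $(\fg,M)$-homomorphism $V\to\widehat{V}_\Theta$ extends continuously to $\widehat{J}_\Theta(V)$.
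By Proposition~\ref{prop:jacquet} (1) and $K_\Theta = MK_\Theta^\circ$, this gives $\Hom_{\fg,M}(V,\widehat{V}_\Theta) = \Hom(J_\Theta(V),V_\Theta)$.
Under these bijections, the inclusion $\widehat{V}_\alpha\subset\widehat{V}_\emptyset$ corresponds to the functor $J$.
Hence
\begin{equation}\label{eq:adjoint}
	\Hom(\bJ_1(V),\bV) = \Hom_{\fg,K}(V,\cP(\bV)).
\end{equation}

A finitely generated submodule $V$ of $\cP(\bV)$ is $Z(\fg)$-finite, so it is a Harish-Chandra module.
By Theorem~\ref{thm:gluing}, the kernel of the corresponding morphism $\bJ_1(V)\to\bV$ is $\bJ_1(V')$ for some $V'\subset V$.
By \eqref{eq:adjoint}, $V' = 0$.
Since $\bV$ is noetherian, it follows that $\cP(\bV)$ is finitely generated and that $\bJ_1(\cP(\bV))\to\bV$ is injective.
By \eqref{eq:adjoint}, every morphism from the essential image of $\bJ_1$ to $\bV$ factors through this subobject.
Finally, $\cP$ is right adjoint to the fully faithful functor $\bJ_1$, so $V\to\cP(\bJ_1(V))$ is an isomorphism.
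\end{proof}

The next proposition shows that the ranks in Theorem~\ref{thm:gluing} cannot be lowered.
Its proof exhibits the condition in rank two, in a generic case, as a braid relation.

\begin{prop}\label{prop:sharp}
If $\#\Pi\ge1$, then $\bJ_0$ is not full.
If $\#\Pi\ge2$, then $\bJ_1$ is not essentially surjective.
\end{prop}
\begin{proof}
Let $\tau$ be trivial, $\Lambda$ the infinitesimal character of $\tau|_M$, and $\mu = \rho$.
The pointwise stabilizer of $\fa_\Theta$ in $W$ is $W_\Theta$.
So we can take $\lambda_0\in\sqrt{-1}\fa_\R^*$ such that, for each $\Theta$, the restrictions $w\lambda_0|_{\fa_\Theta}$ $(w\in W^\Theta)$ are distinct.
Define $Q$ using $I = Z_0\cap\Ker\chi$.
Then $E_w$ has the quotient $\C_{w\lambda-\rho}$, hence $X_w = D_{\emptyset,w}$ is non-zero for all $w\in W$.
An object of $\HC_\Theta$ decomposes according to the imaginary parts of its $\fa_\Theta$-weights, and homomorphisms respect this decomposition.
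By Proposition~\ref{prop:filtration}, the decompositions are
\[
	J_\Theta(Q) = \bigoplus_{w\in W^\Theta}D_{\Theta,w},\qquad
	J(D_{\Theta,w}) = \bigoplus_{y\in W_\Theta w}X_y.
\]
For $w\ne1$, the projection of $J(Q)$ onto $X_w$ is non-zero and kills $\iota(\tau)$.
By Proposition~\ref{prop:stable}, it does not come from an endomorphism of $Q$.

Let $\alpha,\beta\in\Pi$ be distinct.
Define $\bV\in\cB_1$ from $\bJ_1(Q)$ by composing $\varphi_{\emptyset,\alpha}$ with the automorphism of $J(Q)$ which is $2$ on $X_{s_\alpha}$ and $1$ on the other summands.
Assume that $\bV$ is in the essential image.
By Proposition~\ref{prop:stable}, there is $f\colon\bJ_1(Q)\to\bV$ such that $f_\emptyset\circ\iota = \iota$, namely, $f_\emptyset$ is the identity on $X_1$.
Let $\delta\in\Pi$ and $w\in W^{\{\delta\}}$, and suppose that $f_\emptyset$ is a scalar $c$ on $X_w$.
By Lemma~\ref{lem:universal}, $f_\delta$ is the scalar $c$ on $D_{\delta,w}$.
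Hence, on $X_{s_\delta w}$, the map $f_\emptyset$ is $2c$ if $(\delta,w) = (\alpha,1)$, and $c$ otherwise.
Apply this along the two reduced expressions of the longest element $y$ of $W_{\{\alpha,\beta\}}$.
We find that $f_\emptyset$ is both $2$ and $1$ on $X_y$, a contradiction.
\end{proof}

We end by returning to the symmetric variety.
Assume that $G_\R$ is the group of real points of a connected semisimple group $G$ of adjoint type, and let $B\subset G$ be a Borel subgroup.
Let $\HC_{\Theta,\rho}\subset\HC_\Theta$ consist of the modules on which $Z(\fg)$ acts as on the trivial representation.
Localization gives $\HC_{\Theta,\rho}\simeq\Perv_B(G/K_\Theta N_\Theta)$.
By \cite[Theorem 1.2]{AM}, these equivalences identify $J_{\Theta'}$ with the nearby cycle functor
\[
	\Perv_B(G/K_\Theta N_\Theta)\to\Perv_B(G/K_{\Theta'}N_{\Theta'})
\]
attached to the deformation of the De Concini-Procesi compactification to the normal cones of its orbit closures.
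We transport the isomorphisms $J_{\Theta''}\circ J_{\Theta'}\simeq J_{\Theta''}$ to these functors.

\begin{cor}\label{cor:perverse}
Nearby cycles give an equivalence between $\Perv_B(G/K)$ and the category of compatible systems of objects of $\Perv_B(G/K_\Theta N_\Theta)$ with $\#\Theta\le2$.
The functor to the compatible systems with $\#\Theta\le1$ is fully faithful.
\end{cor}
\begin{proof}
Since $J$ is faithful and $Z(\fg)$-linear, $V\in\HC$ belongs to $\HC_{\Pi,\rho}$ if and only if $J(V)\in\HC_{\emptyset,\rho}$.
Hence the corollary follows from Theorem~\ref{thm:gluing}.
\end{proof}

\end{document}
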